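\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}

\title{Horseshoes Carry the Entropy of Generic Smooth Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

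\begin{document}
\maketitle

\begin{abstract}
We show that for a generic $C^r$ self-map or diffeomorphism of a closed manifold, in any dimension and for any $r\in\{1,2,\dots,\infty\}$, every ergodic measure of positive entropy is approximated by hyperbolic horseshoes, both weakly and in entropy. Zero Lyapunov exponents and arbitrary critical sets are allowed. This proves Katok's conjecture that, generically, the growth rate of the number of periodic points is at least the topological entropy. For finite $r\geq2$, the same conclusions hold almost surely for an explicit random perturbation of any given map.
\end{abstract}

\tableofcontents

\section{Introduction}

Topological entropy measures the complexity of a dynamical system, and horseshoes are the simplest source of it. In low dimension they account for all of it. Katok \cite{Kat} \cite{KM} proved that the entropy of a $C^2$ surface diffeomorphism is approximated by that of its horseshoes, and that
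\begin{equation}\label{eqn:Katok}
\limsup_{n\to\infty}\frac1n\log\#\{x: f^nx=x\}\geq\htop(f)
\end{equation}
when the entropy is positive. The reason is that, on a surface, ergodic measures of positive entropy have no zero Lyapunov exponent. The theory of strong positive recurrence (SPR) \cite{BCS} starts from the same fact.

In higher dimension, measures of large entropy need not be hyperbolic. Herman \cite{Her} built a minimal diffeomorphism with positive entropy, which has no periodic point at all. One way to recover hyperbolicity is to assume an entropy inequality. Delplanque and Li \cite{DL} consider maps in dimension $d$ whose entropy exceeds $d-1$ times the growth rate of the derivative. They prove that these maps are SPR, and they use horseshoes to show that the entropy is lower semi-continuous at them. Katok proposed another way: he conjectured in \cite{Kat} that \eqref{eqn:Katok} holds for $C^r$-generic diffeomorphisms in every dimension. For $r\geq2$ the difficulty is that no general $C^r$ closing lemma is known.

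In this paper we show that positive entropy can replace the closing lemma. Our results have the following consequence.

\begin{theorem}[Katok's conjecture]\label{thm:intro}
Let $\M$ be a closed manifold and $r\in\{1,2,\dots,\infty\}$. For $f$ in a residual subset of $\operatorname{Diff}^r(\M)$, or of $C^r(\M,\M)$, either $\htop(f)=0$, or $\htop(f)$ is the supremum of the entropies of the horseshoes of $f$. In the second case \eqref{eqn:Katok} holds, even if one counts only hyperbolic periodic points.
\end{theorem}
\begin{proof}
Combine Theorem \ref{thm:generic} with Proposition \ref{prop:cons}, and note that $\operatorname{Diff}^r(\M)$ is open in $C^r(\M,\M)$.
\end{proof}

\subsection{Preliminaries}\label{sec:pre}

We embed $\M$ in some $\bbR^D$ and use Euclidean distances. Put $D'=D+D^2$. Fix a small $\rho>0$, and let $U$ be the open $\rho$-neighborhood of $\M$. Fix a compactly supported $C^\infty$ map $\Pi:\bbR^D\to\bbR^D$ which is the nearest point projection onto $\M$ near $\overline U$. For $b\in U$, the map $d_b\Pi:\bbR^D\to T_{\Pi b}\M$ has a right inverse of uniformly bounded norm.

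Let $f:\M\to\M$ be continuous. We write $\mathbb P(f)$ for the set of its invariant probability measures and $h_f(\mu)$ for the metric entropy. The weak-$*$ topology is given by the convex distance
$$
W(\mu,\nu)=\sup\Big\{\Big|\int\psi\,d\mu-\int\psi\,d\nu\Big|:\operatorname{Lip}(\psi)\leq1\Big\}.
$$
We set $\mathcal E_n(z)=\frac1n\sum_{0\leq i<n}\delta_{f^iz}$. The natural extension $(\hat\M,\hat f)$ is the shift on the space of orbits $x=(x_i)_{i\in\bbZ}$. Each $\mu\in\mathbb P(f)$ has a unique lift $\hat\mu$, with the same entropy.

Let $f$ be $C^1$. A compact invariant set $\Lambda\subset\hat\M$ is \emph{hyperbolic} if there are splittings $T_{x_0}\M=E^u(x)\oplus E^s(x)$, $x\in\Lambda$, with $df(E^u(x))=E^u(\hat fx)$ and $df(E^s(x))\subset E^s(\hat fx)$, such that $E^u$ is uniformly expanded and $E^s$ is uniformly contracted. A \emph{horseshoe} is a hyperbolic set on which $\hat f$ is conjugate to an irreducible subshift of finite type with positive entropy. For diffeomorphisms this is the usual notion. The \emph{measures of $\Lambda$} are the $\nu\in\mathbb P(f)$ with $\hat\nu(\Lambda)=1$.

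We use two classical facts.
\begin{itemize}
\item[(F1)] Let $(M_i)_{i\in\bbZ}$ be a bounded sequence of matrices, not necessarily invertible. If $(u_i)\mapsto(u_{i+1}-M_iu_i)$ is invertible on bounded sequences, then $(M_i)$ has an exponential dichotomy. Its constants depend only on bounds for the sequence and for the inverse operator (Theorem 7.6.5 in \cite{Hen} and its proof).
\item[(F2)] If $\Lambda$ is a horseshoe of $f$, then every $g$ that is $C^1$-close to $f$ has a horseshoe conjugate to $\Lambda$, by a conjugacy which tends to the identity as $g\to f$ (Section 15 in \cite{Rue}).
\end{itemize}

\subsection{Statements of main results}\label{sec:main}

\begin{definition}[Horseshoe property]
A $C^1$ map $f$ has the \emph{horseshoe property} if, for every ergodic $\mu\in\mathbb P(f)$ with $h_f(\mu)>0$ and every $\gamma>0$, there is a horseshoe with entropy larger than $h_f(\mu)-\gamma$ all of whose measures $\nu$ satisfy $W(\nu,\mu)<\gamma$.
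\end{definition}

The measure $\mu$ is not assumed to be hyperbolic.

\begin{maintheorem}\label{thm:generic}
For every $r\in\{1,2,\dots,\infty\}$, the maps with the horseshoe property form a residual subset of $C^r(\M,\M)$.
\end{maintheorem}

The proof goes through a property which we call \emph{steerability} (Definition \ref{def:steer}). Roughly, it says that whenever many orbit segments join two given places, one can travel between these places with any prescribed small displacement in the neutral directions.

\begin{maintheorem}\label{thm:steer}
Every steerable map has the horseshoe property.
\end{maintheorem}

Steerable maps are obtained by a random construction. Fix an integer $r\geq2$ and put $R=r+1$. Let $\varphi:\bbR^D\to[0,1]$ be $C^\infty$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $k\geq1$, let $Q_k$ be a maximal $e^{-k}$-separated subset of $\M$. Let
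$$
\xi_{k,q}=(a_{k,q},H_{k,q})\in\bbR^D\times\Mat_D(\bbR)=\bbR^{D'},\qquad k\geq1,\ q\in Q_k,
$$
be independent random variables with density proportional to $e^{-|\cdot|}$. Given $k_*\geq1$, define
\begin{equation}\label{eqn:series}
S_\xi(z)=\sum_{k\geq k_*}e^{-Rk}\sum_{q\in Q_k}\varphi\big(e^k(z-q)\big)\big(a_{k,q}+e^kH_{k,q}(z-q)\big).
\end{equation}
The $k$-th term has $C^r$ norm $O(e^{-k}\max_q|\xi_{k,q}|)$. Almost surely this maximum is at most $k^2$ for large $k$. So the series converges in $C^r$, and its sum tends to $0$ as $k_*\to\infty$. We call $\xi$ \emph{admissible} if the series converges in $C^r$ and $\sup|S_\xi|<\rho$.

\begin{maintheorem}\label{thm:random}
Let $2\leq r<\infty$, $f_0\in C^r(\M,\M)$ and $k_*\geq1$. For almost every admissible $\xi$, the map $f_\xi=\Pi\circ(f_0+S_\xi):\M\to\M$ is steerable. In particular, the maps with the horseshoe property are dense in $C^r(\M,\M)$.
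\end{maintheorem}

Thus a single set of full probability works for all the invariant measures of $f_\xi$.

\subsection{Consequences}

\begin{proposition}\label{prop:cons}
Let $f$ have the horseshoe property and $\htop(f)>0$. Then
\begin{itemize}
\item[1.] $\htop(f)$ is the supremum of the entropies of the horseshoes of $f$,
\item[2.] the hyperbolic periodic points satisfy \eqref{eqn:Katok},
\item[3.] the topological entropy is lower semi-continuous at $f$ in the $C^1$-topology,
\item[4.] every number in $[0,\htop(f))$ is the entropy of an ergodic hyperbolic measure,
\item[5.] every ergodic measure of positive entropy is a weak-$*$ limit of measures on hyperbolic periodic orbits.
\end{itemize}
\end{proposition}
\begin{proof}
Item 1 follows from the variational principle, and item 3 from item 1 and (F2). In an irreducible subshift of finite type, the upper growth rate of periodic points equals the entropy, and every smaller nonnegative number is the entropy of an ergodic measure. This gives items 2 and 4. For item 5, take a periodic orbit in each approximating horseshoe.
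\end{proof}

With Theorem \ref{thm:generic}, item 4 is the generic case of Katok's intermediate entropy conjecture. Item 5 is a $C^\infty$-generic ergodic closing lemma for measures of positive entropy. Since residual sets are dense, we also obtain a dichotomy.

\begin{corollary}
Every $C^\infty$ diffeomorphism of a closed manifold is a $C^\infty$-limit of diffeomorphisms which have zero topological entropy or a transverse homoclinic orbit.
\end{corollary}

We do not prove that the measures of maximal entropy of a generic map are themselves hyperbolic, nor that a generic map is SPR. Our method says nothing about measures of zero entropy.

\subsection{Contexts of previous works}

Horseshoe approximation of \emph{hyperbolic} measures is due to Katok \cite{Kat} \cite{KM}. Non-invertible versions are in \cite{Gel} \cite{LY}. Entropy conditions which force hyperbolicity in higher dimension were introduced by Buzzi, see \cite{Buz}. Conditions of this kind lead to SPR in \cite{DL} and in the work of Burguet, Liao and Tong \cite{BLT}. Item 3 of Proposition \ref{prop:cons} is the argument of Section 2.2 in \cite{DL}, with the horseshoe property in place of the entropy condition.

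For measures with a zero exponent, horseshoe approximation is known in some partially hyperbolic settings with one-dimensional center \cite{DGR} \cite{YZ}. In the $C^1$-topology, Ma\~n\'e's ergodic closing lemma \cite{Man} implies that ergodic measures of generic diffeomorphisms are limits of periodic ones \cite{ABC}, and local perturbations can create horseshoes of large entropy \cite{BCF}. Closing lemmas in higher regularity use extra structure, such as a one-dimensional center \cite{GS} or a Hamiltonian structure on a surface \cite{AI}. Equality in \eqref{eqn:Katok} is not generic, by a theorem of Kaloshin \cite{Kal}. To our knowledge, for $r\geq2$ and in arbitrary dimension, it was not known that a generic diffeomorphism with positive entropy has a periodic point.

Several tools below are borrowed. Random perturbations, combined with a count of discretized orbits, are used by Kaloshin and Hunt \cite{KH} and by Tsujii \cite{Tsu}. Lemma \ref{lem:resample} is a variant of the sprinkling argument from percolation theory. The separation of orbits in Lemma \ref{lem:G} is a compression argument in the style of Ornstein and Weiss \cite{OW}. The last step, where closed pseudo-orbits are concatenated and shadowed, follows Katok.

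\subsection{Ideas of the proof}

A typical orbit returns near its starting point after a long time $N$. Hyperbolicity absorbs the stable and unstable components of the gap. In the neutral directions the gap persists, and it may be amplified by a factor $e^{o(N)}$. Recurrence alone does not make it small enough to survive this factor.

We reduce the gap scale by scale. Suppose it is somewhat smaller than $e^{-Rk}$. Since the entropy is positive, the next stretch of the orbit, of length proportional to $k$, has exponentially many alternatives with nearly the same endpoints. They cross exponentially many different bumps of level $k$ in \eqref{eqn:series}. Any one of these bumps would cancel the gap, up to a factor $e^{-ck}$, if its coefficient had a suitable value. The probability that there are so many such opportunities and that no segment realizes the cancellation is doubly exponentially small. Only exponentially many pairs of endpoints have to be considered, so the Borel--Cantelli lemma applies to all of them together. No invariant measure appears in this estimate.

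Repeating the correction along a geometric sequence of levels makes the gap exponentially small in the elapsed time. The same procedure controls the derivative, and lets us multiply the neutral part of the return derivative by a scalar close to $1$. We choose this scalar so that no eigenvalue has modulus one. The correction uses a small fraction of the time $N$, and the remaining time carries almost all the entropy.

\section{From steerability to horseshoes}\label{sec:2}

In this section $R\geq3$ is an integer and $f:\M\to\M$ is $C^2$. We fix an \emph{extension} of $f$, that is, a $C^2$ map $F:\bbR^D\to\bbR^D$ with bounded first and second derivatives such that $F=f\circ\Pi$ on $U$. Constants in $O(\cdot)$ may depend on $F$ and on the fixed parameters, but not on the level $k$ or on the chains considered.

\subsection{Chains and steerability}

Fix a decomposition $\bbR^D=\bbR^{d_u}\times\bbR^{d_c}\times\bbR^{d_s}$. Superscripts $u,c,s$ denote the components of vectors and the blocks of matrices. A \emph{framed point} is a pair $(z,C)\in\bbR^D\times GL_D(\bbR)$. It is \emph{$K$-bounded} if $\|C^{\pm1}\|\leq K$.

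\begin{definition}[Chains]
Let $K\geq1$ and $0<\lambda<1$. A \emph{$(K,\lambda)$-chain} $\Gamma$ of length $n$ consists of $K$-bounded framed points $(z_i,C_i)$, $0\leq i\leq n$, and of matrices
$$
A_i=\diag(A_i^u,I,A_i^s),\qquad \|(A^u_i)^{-1}\|\leq\lambda,\quad\|A^s_i\|\leq\lambda,\qquad0\leq i<n.
$$
Its \emph{errors} are the pairs $(\epsilon_i,E_i)$ given by
$$
\epsilon_i=C_{i+1}^{-1}\big(F(z_i)-z_{i+1}\big),\qquad E_i=C_{i+1}^{-1}\,d_{z_i}F\,C_i-A_i .
$$
Its \emph{drift} is $\Delta(\Gamma)=\sum_i(\epsilon_i^c,E_i^{cc})\in\bbR^{d_c}\times\Mat_{d_c}(\bbR)$.
\end{definition}

Being a chain does not depend on $F$; only the errors and the drift do. The drift is additive under concatenation. We measure errors, drifts and differences of framed points with the norms
$$
\|(\epsilon,E)\|_k=\max\big\{e^{Rk}|\epsilon|,\ e^{(R-1)k}\|E\|\big\}.
$$
The \emph{$k$-error} of a chain is $\max_i\|(\epsilon_i,E_i)\|_k$.

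A \emph{choice of parameters} consists of $(d_u,d_c,d_s)$, of rational numbers $\lambda\in(0,1)$ and $\delta\in(0,\frac1{10}]$, and of an integer $T\geq3$. We put $K_k=e^{\delta k/100}$.

\begin{definition}[Rich pairs]\label{def:rich}
A pair $(\bp,\bq)$ of framed points is \emph{$k$-rich} if there are at least $e^{6D'\delta k}$ $(K_k,\lambda)$-chains of length $Tk$ from $\bp$ to $\bq$, each with a marked index $1\leq i\leq Tk-2$, such that
\begin{itemize}
\item[1.] each chain has its points in $\M$ and has $k$-error at most $e^{-k}$,
\item[2.] in each chain, $z_{i+1}=f(z_i)$, and $C_j(\bbR^{d_c})\subset T_{z_j}\M$ for $j=i,i+1$,
\item[3.] in each chain, $|z_j-z_i|\geq5e^{-k}$ for all $j\neq i$,
\item[4.] the marked points of different chains are at distance at least $5e^{-k}$.
\end{itemize}
\end{definition}

\begin{definition}[Steerability]\label{def:steer}
The map $f$ is \emph{steerable} if, for some $R$ and some extension $F$, the following holds for every choice of parameters and all sufficiently large $k$. For every $k$-rich pair $(\bp,\bq)$ and every $v\in\bbR^{d_c}\times\Mat_{d_c}(\bbR)$ with $\|v\|_k\leq e^{-\delta k}$, there is a $(K_k,\lambda)$-chain $\Gamma$ of length $Tk$ from $\bp$ to $\bq$, with $k$-error at most $e^{\delta k}$, such that
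$$
\|\Delta(\Gamma)-v\|_k\leq e^{-4\delta k}.
$$
\end{definition}

\begin{lemma}[Moving an endpoint]\label{lem:move}
Consider a $(2K_k,\lambda)$-chain with $k$-error at most $e^k$. If an endpoint is replaced by a $2K_k$-bounded framed point at $\|\cdot\|_k$-distance $\tau$, then the adjacent error changes by $O(K_k^3\tau)$ in $\|\cdot\|_k$, and the other errors do not change. In particular, the change is at most $e^{-k}$ if $\tau\leq e^{-2k}$ and $k$ is large.
\end{lemma}
\begin{proof}
This follows from the formulas for $\epsilon_i$ and $E_i$, since $F$ and $dF$ are Lipschitz and $\|C'^{-1}-C^{-1}\|\leq4K_k^2\|C'-C\|$.
\end{proof}

The next lemma is one step of Newton's method. It shows that the drift is the only obstruction to improving a chain.

\begin{lemma}[Correction]\label{lem:Newton}
Fix $L\geq1$ and $\lambda_1<1$ with $\lambda_1^T\leq e^{-1}$. Let $k$ be large and $\lambda+e^{-k}\leq\lambda_1$. Let $\Gamma$ be a $(K_k,\lambda)$-chain of length $n\leq2Lk$, with $k$-error at most $e^{\delta k}$ and $\|\Delta(\Gamma)\|_k\leq e^{-4\delta k}$. Assume that its first $Tk$ and its last $Tk$ errors vanish. Then there is a $(2K_k,\lambda+e^{-k})$-chain with the same length and endpoints, and with $k$-error at most $e^{-3\delta k}$.
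\end{lemma}
\begin{proof}
Write $K=K_k$, $\eta=e^{-Rk}$ and $\zeta=e^{-(R-1)k}$. Then $\eta=e^{-k}\zeta$ and $\zeta\leq e^{-2k}$. Let $E_i^\circ=\diag(E_i^{uu},0,E_i^{ss})$.

\medskip\noindent\textbf{Step 1:} The linear equations. We solve
\begin{equation}\label{eqn:lin}
u_{i+1}=A_iu_i+\epsilon_i,\qquad X_{i+1}A_i=A_iX_i+E_i-E_i^\circ .
\end{equation}
The components $u^s,u^c$ are computed forward from the value $0$ at $i=0$. The component $u^u$ is computed backward from the value $0$ at $i=n$. Set $X_i^{uu}=0$ and $X_i^{ss}=0$. With $A_i^c=I$, define the other blocks by
\begin{align*}
X_0^{ab}&=0,& X^{ab}_{i+1}&=(A_i^aX_i^{ab}+E_i^{ab})(A_i^b)^{-1}&&\text{for }ab\in\{sc,su,cu,cc\},\\
X_n^{ab}&=0,& X^{ab}_{i}&=(A_i^a)^{-1}(X_{i+1}^{ab}A_i^b-E_i^{ab})&&\text{for }ab\in\{cs,us,uc\}.
\end{align*}
The recursions for $u^c$ and $X^{cc}$ are plain sums, and $(u_n^c,X_n^{cc})=\Delta(\Gamma)$. All the others contract by a factor at most $\lambda$. Hence
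$$
\|(u_i,X_i)\|_k=O(ke^{\delta k})\quad\text{for all }i.
$$
The errors vanish near both ends and $\lambda^{Tk}\leq e^{-k}$. So we also have
\begin{equation}\label{eqn:ends}
\|(u_i,X_i)\|_k=O(e^{-4\delta k})\quad\text{for }i=0\text{ and }i=n .
\end{equation}

\medskip\noindent\textbf{Step 2:} The new chain. Put $z_i'=z_i+C_iu_i$, $C_i'=C_i(I+X_i)$ and $A_i'=A_i+E_i^\circ$. Since $\|E_i^\circ\|\leq e^{\delta k}\zeta$, this is a $(2K,\lambda+e^{-k})$-chain. By Taylor's formula and \eqref{eqn:lin}, its errors satisfy
\begin{align*}
(I+X_{i+1})\epsilon_i'&=E_iu_i+O(K^3|u_i|^2),\\
(I+X_{i+1})E_i'&=E_iX_i-X_{i+1}E_i^\circ+O(K^3|u_i|).
\end{align*}
Dividing the first line by $\eta$ and the second by $\zeta$, we get
$$
\|(\epsilon_i',E_i')\|_k=O\big(k^2K^3e^{-(1-2\delta)k}\big)\leq e^{-4\delta k}.
$$
Finally we put the two endpoints back at their original values. By \eqref{eqn:ends} and Lemma \ref{lem:move}, the resulting $k$-error is $O(K^4e^{-4\delta k})$, which is at most $e^{-3\delta k}$.
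\end{proof}

\subsection{Typical orbits}

Until the end of Section \ref{sec:2}, we fix an ergodic measure $\mu$ with $h_f(\mu)>0$, a number $\gamma\in(0,\frac15)$, and $\kappa\geq1$ such that $f$ is $e^\kappa$-Lipschitz.

Apply the semi-invertible Oseledets theorem \cite{FLQ} to the bounded cocycle $x\mapsto d_{x_0}F$ over $(\hat f,\hat\mu)$. It gives a measurable splitting $\bbR^D=E^u\oplus E^c\oplus E^s$ according to the positive, zero and negative exponents, where $-\infty$ is allowed. The cocycle maps $E^u(x)$ and $E^c(x)$ isomorphically onto $E^u(\hat fx)$ and $E^c(\hat fx)$, and it maps $E^s(x)$ into $E^s(\hat fx)$. Let $d_u,d_c,d_s$ be the dimensions. Since $E^c(x)$ lies in the image of $dF$, it is tangent to $\M$.

\begin{lemma}[Lyapunov frames]\label{lem:frames}
There are a rational $\lambda_0\in(0,1)$ and a measurable map $C:\hat\M\to GL_D(\bbR)$, which sends the three factors of $\bbR^D$ onto $E^u,E^c,E^s$, such that almost everywhere
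$$
C(\hat fx)^{-1}\,d_{x_0}F\,C(x)=\diag\big(A^u(x),A^c(x),A^s(x)\big),\qquad\|(A^u)^{-1}\|,\|A^s\|\leq\lambda_0 .
$$
If $B_i(x)$, $i\in\bbZ$, is the cocycle generated by $A^c$, then $\|C(\hat f^ix)^{\pm1}\|$ and $\|B_i(x)^{\pm1}\|$ are at most $e^{o(|i|)}$.
\end{lemma}
\begin{proof}
This is standard, but we check that critical points do no harm. The logarithm of the Jacobian of $dF$ on $E^u\oplus E^c$ is bounded above, and its Birkhoff average is the sum of the nonnegative exponents. So it is integrable, and so is $\psi=\log^+\|(dF|_{E^u\oplus E^c})^{-1}\|$. The two-sided Oseledets theorem therefore applies to $E^u$ and to $E^c$.

Choose $\lambda_0$ with $|\log\lambda_0|$ smaller than the modulus of every nonzero exponent. Use the Euclidean norm on $E^c$, and the norms
$$
\Big(\sum_{n\geq0}\lambda_0^{-2n}|dF^{-n}w|^2\Big)^{1/2}\text{ on }E^u,\qquad\Big(\sum_{n\geq0}\lambda_0^{-2n}|dF^{n}w|^2\Big)^{1/2}\text{ on }E^s .
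$$
Let $C(x)$ be an isometry from each factor onto the corresponding space. The bounds on $A^u$, $A^s$ and $B_i$ follow, and $\|C\|\leq\sqrt3$.

It remains to bound $C^{-1}$. Let $g$ be the logarithm of the maximal ratio between one of the two norms above and the Euclidean norm, or the logarithm of the norm of the projection $\pi^a$ onto $E^a$, for $a\in\{u,c\}$ with $d_a>0$. Note that $\pi^a(x)=(dF|_{E^a})^{-1}\pi^a(\hat fx)\,dF$. In each case, one of the functions $\pm(g\circ\hat f-g)$ is at most $\psi+O(1)$. By Birkhoff's theorem and Poincar\'e recurrence, $g\circ\hat f-g$ is then integrable with mean zero. So $g(\hat f^ix)=o(|i|)$.
\end{proof}

We attach to $x$ the framed points
$$
\bx_i=(x_i,C_i(x)),\qquad C_i(x)=C(\hat f^ix)\diag(I,B_i(x),I).
$$
With the matrices $\diag(A^u(\hat f^ix),I,A^s(\hat f^ix))$, any finite stretch of $(\bx_i)$ is a chain whose errors vanish.

Choose a finite partition $\cP$ of $\M$, generated by small balls, such that
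$$
h:=h_f(\mu,\cP)>(1-\gamma)h_f(\mu).
$$
Let $\bd(z)$ be the distance from $z$ to $\M\setminus\cP(z)$. We choose each radius at a point where the measure of the ball is differentiable as a function of the radius. Then $\mu\{\bd\leq t\}=O(t)$. Write $\cP^n=\bigvee_{0\leq i<n}f^{-i}\cP$. The \emph{name} of $x$ on $[s,t)$ is the sequence $(\cP(x_i))_{s\leq i<t}$.

\begin{lemma}\label{lem:G}
There is a set $G\subset\hat\M$ with $\hat\mu(G)>0$ such that, as $n\to\infty$ and uniformly in $x\in G$,
\begin{itemize}
\item[(G1)] $\|C_i(x)^{\pm1}\|,\|B_i(x)^{\pm1}\|\leq e^{o(n)}$ for $|i|\leq n$,
\item[(G2)] $\mu(\cP^i(x_0))=e^{-hi+o(n)}$ for $0\leq i\leq n$, and $W(\mathcal E_n(x_0),\mu)\to0$,
\item[(G3)] $\bd(x_i)\geq e^{-o(n)}$ for $0\leq i\leq n$,
\item[(G4)] $|x_i-x_j|\geq e^{-o(n)}$ for $0\leq i<j\leq n$.
\end{itemize}
\end{lemma}
\begin{proof}
By Egorov's theorem, it suffices to prove each property almost everywhere. Property (G1) follows from Lemma \ref{lem:frames}. Property (G2) follows from the theorems of Shannon--McMillan--Breiman and Birkhoff, and (G3) from the Borel--Cantelli lemma.

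For (G4), fix $\varepsilon\in(0,1)$ and let $l=\lfloor\varepsilon n/(2\kappa)\rfloor$. Suppose that $x$ satisfies (G2) and (G3), that $n$ is large, and that $|x_i-x_j|<e^{-\varepsilon n}$ with $0\leq i<j\leq n$. The orbits of $x_i$ and $x_j$ stay $e^{-\varepsilon n/2}$-close for $l$ steps. By (G3), the names of $x$ on $[i,i+l)$ and on $[j,j+l)$ agree. So the atom $\cP^{j+l}(x_0)$ is determined by $i$, $j$ and $\cP^j(x_0)$. By (G2), its measure is at most $e^{-hl/2}\mu(\cP^j(x_0))$. The union of all atoms with these two properties has measure at most $n^2e^{-hl/2}$. This is summable in $n$, so the Borel--Cantelli lemma concludes.
\end{proof}

\subsection{Entropy gives rich pairs}

Let $x\in G$ and $0\leq s<t$. A point $y\in G$ is a \emph{$k$-alternative} to $x$ on $[s,t]$ if
$$
\|\by_s-\bx_s\|_k\leq e^{-2k}\quad\text{and}\quad\|\by_t-\bx_t\|_k\leq e^{-2k}.
$$
Suppose that $t=O(k)$ and $k$ is large. By (G1) and Lemma \ref{lem:move}, the sequence
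\begin{equation}\label{eqn:alt}
\bx_s,\ \by_{s+1},\dots,\by_{t-1},\ \bx_t
\end{equation}
is then a $(K_k,\lambda_0)$-chain with $k$-error at most $e^{-k}$.

\begin{lemma}[Many alternatives]\label{lem:alt}
There is a constant $c_0$, depending only on $D$ and $R$, with the following property. For almost every $x\in G$, every integer $L\geq1$, all large $k$ and all $0\leq s<t\leq Lk$, the $k$-alternatives to $x$ on $[s,t]$ have at least $e^{h(t-s)-c_0k}$ different names on $[s,t)$.
\end{lemma}
\begin{proof}
Fix $L$. For large $k$, the pairs $(\by_s,\by_t)$, $y\in G$, lie in the ball of radius $e^k$ of $\bbR^{2D'}$. Cut this ball into at most $e^{c_1k}$ cells, each of $\|\cdot\|_k$-diameter at most $e^{-2k}$ in both factors. One can take $c_1=2D'(R+4)$.

Let $V(x)$ be the set of $y\in G$ which give the same cell as $x$ and satisfy $\cP^s(y_0)=\cP^s(x_0)$. The points of $V(x)$ are $k$-alternatives to $x$. Summing over cells and atoms, we see that the set of $x\in G$ with
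$$
\hat\mu(V(x))<e^{-(c_1+1)k}\mu(\cP^s(x_0))
$$
has measure at most $e^{-k}$. There are $O(k^2)$ pairs $(s,t)$. So for almost every $x\in G$ and all large $k$, this inequality fails for every pair.

By (G2), we then have $\hat\mu(V(x))\geq e^{-hs-(c_1+2)k}$, while $\mu(\cP^t(y_0))\leq e^{-ht+k}$ for $y\in G$. All points of $V(x)$ have the same name on $[0,s)$. The lemma follows with $c_0=c_1+3$.
\end{proof}

We now fix $\lambda_1\in(\lambda_0,1)$ and choose the parameters $\lambda=\lambda_0$, $T$ and $\delta$ so that
\begin{equation}\label{eqn:param}
hT\geq2c_0,\qquad\lambda_1^T\leq e^{-1},\qquad 6D'\delta\leq\frac h{7\kappa}.
\end{equation}

\begin{lemma}\label{lem:rich}
Let $x$ satisfy Lemma \ref{lem:alt} and let $L\geq1$ be an integer. For all large $k$ and all $s\geq0$ with $s+Tk\leq Lk$, the pair $(\bx_s,\bx_{s+Tk})$ is $k$-rich.
\end{lemma}
\begin{proof}
Let $t=s+Tk$, and let $Y$ be the set of $k$-alternatives to $x$ on $[s,t]$. They have at least $e^{hTk/2}$ names on $[s,t)$. Put $l=\lfloor k/(2\kappa)\rfloor$, and consider the times $i=s+1,\ s+1+l,\ s+1+2l,\dots$ which are at most $t-2$. There are at most $3\kappa T$ of them.

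We claim that for one of these times the set $\{y_i:y\in Y\}$ contains $e^{hk/(7\kappa)}$ points at mutual distance at least $5e^{-k}$. Otherwise each of these sets is covered by at most $e^{hk/(7\kappa)}$ balls of radius $5e^{-k}$. Two points of such a ball stay $10e^{-k/2}$-close for $l$ steps, so by (G3) the ball determines the name on $[i,i+l)$. The number of names on $[s,t)$ is then at most $(\#\cP)^2e^{3hTk/7}$, a contradiction for large $k$.

Take the corresponding chains \eqref{eqn:alt}, marked at this time. Item 4 of Definition \ref{def:rich} is the claim, and item 3 follows from (G4). Items 1 and 2 hold by construction. There are enough chains by \eqref{eqn:param}.
\end{proof}

\subsection{Connecting two typical orbits}

From now on $f$ is steerable. For $y\in G$ and $\sigma\in[1,2]$, we rescale the neutral part of the frames by setting
$$
\by_i^\sigma=\big(y_i,\ C_i(y)\diag(I,\sigma^{-1}I,I)\big).
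$$
Stretches of $(\by^\sigma_i)$ are still chains whose errors vanish.

Let $\theta=\frac{R+3\delta}{R+2\delta}\in(1,2)$ and $L=\lceil7T/(\theta-1)\rceil$. Given a large integer $k_0$, define
$$
k_{j+1}=\lfloor\theta k_j\rfloor,\qquad t_0=1,\qquad t_{j+1}=t_j+2Tk_j .
$$
Then $k_{j+1}\geq\frac{1+\theta}2k_j$, and therefore
\begin{equation}\label{eqn:times}
Tk_{j+1}\leq t_{j+1}\leq Lk_j .
\end{equation}

The next proposition turns closeness at one fixed scale into a connection whose error is exponentially small in its length.

\begin{proposition}[Connecting]\label{prop:connect}
Let $x\in G$ satisfy Lemma \ref{lem:alt}, and let $k_0$ be large enough, depending on $x$. Let $y\in G$ and $\sigma\in[1,2]$ satisfy $\|\by_0^\sigma-\bx_0\|_{k_0}\leq e^{-2k_0}$. Then for every $j\geq0$ there is a $(K_{k_j},\lambda_1)$-chain $\Gamma_j$ of length $2t_j$, from $\by^\sigma_{-t_j}$ to $\bx_{t_j}$, whose $k_j$-error is at most $e^{-2\delta k_j}$.
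\end{proposition}
\begin{proof}
We argue by induction, with $\lambda_1$ replaced by $\lambda_0+\sum_{i<j}e^{-k_i}$. This number is less than $\lambda_1$ for all $j$ if $k_0$ is large. By Lemma \ref{lem:move}, we can take $\Gamma_0=(\by^\sigma_{-1},\bx_0,\bx_1)$.

Suppose that $\Gamma_j$ is built, and write $k=k_j$, $t=t_j$. Then
$$
\|\Delta(\Gamma_j)\|_k\leq2te^{-2\delta k}\leq e^{-\delta k}.
$$
By Lemma \ref{lem:rich}, the pair $(\bx_t,\bx_{t+Tk})$ is $k$-rich. Apply steerability to this pair with $v=-\Delta(\Gamma_j)$, and let $\Gamma'$ be the resulting chain. Concatenate the four chains
$$
(\by^\sigma_i)_{-t_{j+1}\leq i\leq-t},\qquad\Gamma_j,\qquad\Gamma',\qquad(\bx_i)_{t+Tk\leq i\leq t_{j+1}} .
$$
By (G1) and \eqref{eqn:times}, all the framed points are $K_k$-bounded, and the length is $2t_{j+1}\leq2Lk$. The $k$-error is at most $e^{\delta k}$ and the drift has norm at most $e^{-4\delta k}$. The first and last pieces have no errors, and both have length at least $Tk$.

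Let $\Gamma_{j+1}$ be the chain given by Lemma \ref{lem:Newton}. With $k'=k_{j+1}$, we have $2K_k\leq K_{k'}$. Since $k'\leq\theta k$, the $k'$-error of $\Gamma_{j+1}$ is at most
$$
e^{R(k'-k)}e^{-3\delta k}\leq e^{-2\delta k'}.
$$
The lower bounds required for $k$ do not depend on $j$, $y$ or $\sigma$. So they all hold when $k_0$ is large.
\end{proof}

\subsection{Constructing the horseshoe}

\begin{proof}[Proof of Theorem \ref{thm:steer}]
Apply Poincar\'e recurrence to the sets $\{x\in G:\bx_0\in O\}$, where $O$ runs over a countable basis of open sets. We obtain $x\in G$ and $k_0$ as in Proposition \ref{prop:connect} such that, for infinitely many $N\geq1$,
$$
y:=\hat f^Nx\in G\quad\text{and}\quad\|\by_0-\bx_0\|_{k_0}\leq\tfrac12e^{-2k_0}.
$$
We keep $x$ and $k_0$ fixed and let $N$ tend to infinity along these integers.

\medskip\noindent\textbf{Step 1:} Choice of $\sigma$ and of the level.

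There is $s_0>0$, independent of $N$, such that Proposition \ref{prop:connect} applies whenever $0\leq\log\sigma\leq s_0$. Let $B=B_N(x)$ and $s_1=s_0/(4D)$. Since $B$ has at most $D$ eigenvalues, we can choose $\sigma$ in this range so that every eigenvalue $\alpha$ of $\sigma B$ satisfies
\begin{equation}\label{eqn:gap}
\big|\log|\alpha|\big|\geq s_1 .
\end{equation}
Let $j$ be the largest index with $t_j\leq\gamma N$. Write $t=t_j$, $k=k_j$ and $K=K_k$. By \eqref{eqn:times},
$$
Tk\leq\gamma N\leq Lk .
$$
In particular $o(N)=o(k)$.

\medskip\noindent\textbf{Step 2:} A family of loops.

By Lemma \ref{lem:alt} and \eqref{eqn:param}, there is a set $\mathcal A$ of $k$-alternatives to $x$ on $[t,N-t]$, with pairwise different names on $[t,N-t)$, such that
$$
\#\mathcal A\geq e^{h(N-2t)-c_0k}\geq e^{h(1-3\gamma)N}.
$$
For $w\in\mathcal A$, follow $\Gamma_j$ and then the chain \eqref{eqn:alt} defined by $w$. This gives a $(K,\lambda_1)$-chain of length $N$ from $\by^\sigma_{-t}$ to $\bx_{N-t}$, with $k$-error at most $1$. Its two endpoints have the same position. Since $B_{N-t}(x)=B_{-t}(y)B$, its last frame is its first frame multiplied on the right by
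$$
J=\diag(I,\sigma B,I).
$$
Replace the last frame by the first one, and multiply the last matrix $A_i$ on the left by $J$. The last error is then multiplied by $J$, and $\|J\|\leq e^{o(k)}$. We call the result the \emph{loop} of $w$. Since $R\geq3$, its errors satisfy
\begin{equation}\label{eqn:looperr}
|\epsilon_i|\leq e^{-k},\qquad\|E_i\|\leq e^{-k}.
\end{equation}

Next we arrange a common marker. Let $\varrho=e^{-o(N)}$ be a lower bound in both (G3) and (G4) for $n=N$. The $N-2t-1$ points $w_i$, $t<i<N-t$, are $\varrho$-separated, and they outnumber the $2t+1$ points of $\Gamma_j$. So one of them is at distance at least $\varrho/2$ from all the other points of the loop. Apply the pigeonhole principle to its index, and to its position up to $\varrho/8$. After shrinking $\mathcal A$, we have
$$
\#\mathcal A\geq e^{h(1-4\gamma)N},
$$
and there is a point $z_*$ such that all loops are $\varrho/8$-close to $z_*$ at one common time, and $3\varrho/8$-far from $z_*$ at all other times.

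By (G3), the names of two elements of $\mathcal A$ agree at time $t$. So they differ at some time in $(t,N-t)$, and at that time the two loops are at distance at least $\varrho$.

\medskip\noindent\textbf{Step 3:} Shadowing.

For $\underline w\in\mathcal A^\bbZ$, concatenate the loops to get a sequence $(z_i,C_i,A_i)_{i\in\bbZ}$. We claim that
$$
\mathcal T:(u_i)\mapsto(u_{i+1}-A_iu_i)
$$
is invertible on $\ell^\infty(\bbZ,\bbR^D)$, with $\|\mathcal T^{-1}\|\leq e^{o(k)}$ uniformly in $\underline w$.

On the unstable and stable components, the inverse is a geometric series with norm at most $(1-\lambda_1)^{-1}$. On the neutral component, summing the equation $\mathcal Tu=g$ over each loop gives
$$
u^c_{(l+1)N}=\sigma B\,u^c_{lN}+g'_l,\qquad|g'_l|\leq e^{o(k)}\|g\|_\infty .
$$
By \eqref{eqn:gap} this equation has a unique bounded solution. It is the convolution of $g'$ with the Laurent coefficients of $\alpha\mapsto(\alpha I-\sigma B)^{-1}$ on the annulus $|\log|\alpha||\leq s_1/2$. By Cramer's rule and (G1), this function is bounded there by $e^{o(k)}$. By Cauchy's estimates, the norms of its coefficients have sum at most $e^{o(k)}$. The intermediate values $u_i^c$ are obtained by summing at most $N$ terms. This proves the claim.

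The sequence $\tilde z_i=z_i+C_iu_i$ is an orbit of $F$ if and only if $\mathcal Tu=\mathcal N(u)$, where
$$
\mathcal N(u)_i=C_{i+1}^{-1}\big(F(z_i+C_iu_i)-z_{i+1}\big)-A_iu_i .
$$
By \eqref{eqn:looperr}, we have $\|\mathcal N(0)\|\leq e^{-k}$. On the ball $\|u\|_\infty\leq e^{-k/2}$ we have $\|d\mathcal N\|=O(K^3e^{-k/2})$. So $\mathcal T^{-1}\mathcal N$ maps this ball into itself with Lipschitz constant at most $\frac12$. Its unique fixed point gives an orbit with
$$
|\tilde z_i-z_i|\leq Ke^{-k/2}<\varrho/16 .
$$
This orbit visits $U$ in every loop. Since $F(U)\subset\M$, it lies in $\M$, and it is an orbit of $f$.

\medskip\noindent\textbf{Step 4:} Conclusion.

By uniqueness of the fixed point, the orbit depends continuously on $\underline w$ and commutes with the shift. Let $\Lambda\subset\hat\M$ be the set of these orbits and of their iterates under $\hat f$. The visits near $z_*$ determine the time modulo $N$, and the separation of the loops then determines $\underline w$. So $\Lambda$ is conjugate to the tower of height $N$ over $\mathcal A^\bbZ$. This is an irreducible subshift of finite type, with entropy
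$$
\frac1N\log\#\mathcal A\geq(1-4\gamma)(1-\gamma)h_f(\mu).
$$

At each fixed point, the operator $\mathcal T-d\mathcal N$ has an inverse of norm at most $2\|\mathcal T^{-1}\|$. By (F1), the matrices $C_{i+1}^{-1}\,d_{\tilde z_i}F\,C_i$ have an exponential dichotomy, uniformly in $\underline w$. The frames are bounded, so the same holds for $(d_{\tilde z_i}F)$. The unstable spaces lie in the image of $dF$, hence in $T\M$. Intersecting the stable spaces with $T\M$, we see that $\Lambda$ is hyperbolic.

Finally, along the loop of $w$ the orbit is $o(1)$-close to $(w_i)_{0\leq i<N}$, except for at most $2\gamma N+1$ of its points. By (G2) and convexity, every measure $\nu$ of $\Lambda$ satisfies $W(\nu,\mu)\leq2\gamma\operatorname{diam}\M+o(1)$. As $\gamma$ is arbitrary, $f$ has the horseshoe property.
\end{proof}

\section{Implications for generic maps}

In this section we deduce Theorem \ref{thm:generic} from the density statement in Theorem \ref{thm:random}. Entropy is not upper semi-continuous in finite regularity, so we work with entropy at a fixed scale.

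For $m\geq1$, fix a finite $\frac1m$-dense set $Y_m\subset\M$. For $t\in[\frac2m,\frac3m]$, let $\cP_{m,t}$ be the partition generated by the balls of radius $t$ centered in $Y_m$. For a continuous map $f$ and $\nu\in\mathbb P(f)$, put
$$
h_m(f,\nu)=m\int_{2/m}^{3/m}h_f(\nu,\cP_{m,t})\,dt=\inf_{n\geq1}\frac mn\int_{2/m}^{3/m}H_\nu(\cP_{m,t}^n)\,dt .
$$

\begin{lemma}\label{lem:hm}
The function $h_m$ is upper semi-continuous in $(f,\nu)$, for the $C^0$ and weak-$*$ topologies. It is the average of its values on the ergodic components of $\nu$. Moreover $h_m(f,\nu)\leq\min\{\#Y_m,h_f(\nu)\}$, and $h_m(f,\nu)\to h_f(\nu)$ as $m\to\infty$.
\end{lemma}
\begin{proof}
The law of $(z,fz,\dots,f^{n-1}z)$ under $\nu$ depends continuously on $(f,\nu)$. For a given $\nu$, we have $\nu(\partial\cP_{m,t})=0$ for all but countably many $t$. By dominated convergence, each term of the infimum is therefore continuous in $(f,\nu)$. The other statements are standard properties of $h_f(\nu,\cP_{m,t})$, since $\cP_{m,t}$ has at most $2^{\#Y_m}$ atoms, each of diameter at most $6/m$.
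\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Consider the countably many tuples $\iota=(m,n,a,\gamma,\mu_0)$, where $m,n\geq1$ are integers, $a,\gamma>0$ are rational, and $\mu_0$ lies in a fixed countable dense set of probability measures on $\M$. Let $Z_\iota$ be the set of continuous maps $f$ for which some $\nu\in\mathbb P(f)$ satisfies
\begin{equation}\label{eqn:Z}
h_m(f,\nu)-\frac{\#Y_m}\gamma\int W(\mathcal E_n(z),\mu_0)\,d\nu(z)\geq a .
\end{equation}
By Lemma \ref{lem:hm} and compactness, $Z_\iota$ is closed in the $C^0$-topology. If $\nu$ satisfies \eqref{eqn:Z}, then so does one of its ergodic components $\nu'$. By convexity of $W$, this component satisfies $h_f(\nu')\geq a$ and $W(\nu',\mu_0)\leq\gamma$.

Let $O_\iota$ be the set of $C^1$ maps having a horseshoe with entropy larger than $a-\gamma$, all of whose measures are at distance less than $2\gamma$ from $\mu_0$. By (F2), it is $C^1$-open. By the previous paragraph, every map in $Z_\iota$ with the horseshoe property belongs to $O_\iota$.

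The set $Z_\iota\setminus O_\iota$ is thus closed among $C^1$ maps. We claim that it has empty interior in $C^r(\M,\M)$. Otherwise there are a finite $r'\geq2$ and a nonempty open set $\mathcal U\subset C^{r'}(\M,\M)$ all of whose $C^\infty$ elements lie in $Z_\iota\setminus O_\iota$. These elements are dense in $\mathcal U$, so $\mathcal U\subset Z_\iota\setminus O_\iota$. But $\mathcal U$ contains a map with the horseshoe property, by Theorem \ref{thm:random}. This is a contradiction.

Hence the maps which lie in none of the sets $Z_\iota\setminus O_\iota$ form a residual subset of $C^r(\M,\M)$. Let $f$ be such a map, let $\mu$ be ergodic with $h_f(\mu)>0$, and let $\gamma>0$ be rational. Choose a rational $a>0$ and an integer $m$ with
$$
h_f(\mu)-\gamma<a<h_m(f,\mu).
$$
By Birkhoff's theorem, \eqref{eqn:Z} holds with $\nu=\mu$ if $\mu_0$ is close enough to $\mu$ and $n$ is large. We may assume $W(\mu_0,\mu)<\gamma$. Then $f\in Z_\iota$, so $f\in O_\iota$. This gives a horseshoe with entropy larger than $h_f(\mu)-2\gamma$, whose measures are $3\gamma$-close to $\mu$.
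\end{proof}

\section{Proof of the steerability of random maps}

\subsection{A resampling inequality}

The chains which make a pair rich depend on the random map, so we cannot treat them as fixed independent trials. The next lemma deals with this dependence.

Let $Q$ be a finite set, and let $\xi=(\xi_q)_{q\in Q}$ be independent variables in $\bbR^{D'}$ with density proportional to $e^{-|\cdot|}$. Let $m\geq1$. For each $I\subset Q$ with $\#I\leq m$, let $\Omega_I$ be a Borel event which depends only on $(\xi_q)_{q\in I}$.

We say that $q$ is \emph{$p$-pivotal} at $\xi$ if, for some $I$, the following set has Lebesgue measure at least $p$: the set of $w\in\bbR^{D'}$, $|w|\leq1$, such that $\Omega_I$ occurs after $\xi_q$ is replaced by $\xi_q+w$.

\begin{lemma}\label{lem:resample}
There is $c>0$, depending only on $D'$, such that
$$
\operatorname{Prob}\big(\text{no $\Omega_I$ occurs and at least $N$ indices are $p$-pivotal}\big)\leq\frac mc\exp\Big(-\frac{cpN}m\Big).
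$$
\end{lemma}
\begin{proof}
Consider the partition of $\bbR^{D'}$ into the cubes of the lattice $8\bbZ^{D'}$, and its translates by the vectors of $\{0,4\}^{D'}$. Every ball of radius $1$ lies in a cube of one of these $2^{D'}$ partitions. We add two independent random choices, both independent of $\xi$. We pick one of the partitions uniformly. We also pick a set $Q'\subset Q$ which contains each index independently with probability $\frac1{2m}$.

Let $\mathcal F$ be the $\sigma$-algebra generated by the partition, the set $Q'$, the variables $\xi_q$ for $q\notin Q'$, and the cubes containing $\xi_q$ for $q\in Q'$. Say that $q\in Q'$ is \emph{ready} if there is $I$ with $I\cap Q'\subset\{q\}$ such that $\Omega_I$ occurs for a set of values of $\xi_q$, inside its cube, of measure at least $p$. The set of ready indices is $\mathcal F$-measurable.

Given $\mathcal F$, the variables $\xi_q$, $q\in Q'$, are independent. Their densities on their cubes are at least some $c'=c'(D')>0$, because $e^{-|\cdot|}$ varies by a bounded factor on each cube. Hence, for every $N'>0$,
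\begin{equation}\label{eqn:ready}
\operatorname{Prob}(\text{no $\Omega_I$ occurs and at least $N'$ indices are ready})\leq e^{-c'pN'}.
\end{equation}

Now fix $\xi$, and let $q$ be $p$-pivotal, with associated set $I$. Then $q$ is ready as soon as $q\in Q'$, the set $Q'$ avoids $I\setminus\{q\}$, and the unit ball around $\xi_q$ lies in one cube. These three conditions hold together with probability at least
$$
\beta=2^{-D'}\cdot\frac1{2m}\cdot\frac12 .
$$
So the proportion of pivotal indices which are ready has expectation at least $\beta$. It is therefore at least $\beta/2$ with probability at least $\beta/2$. Integrating over the $\xi$ in the event of the statement, and using \eqref{eqn:ready} with $N'=\beta N/2$, we bound the probability of that event by $\frac2\beta e^{-c'p\beta N/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:random}}

\begin{proof}
Extend $f_0$ to a $C^r$ map of $\bbR^D$, and put
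$$
g_\xi=f_0+S_\xi,\qquad F_\xi=\Pi\circ g_\xi\circ\Pi .
$$
These maps are defined whenever \eqref{eqn:series} converges in $C^r$. If $\xi$ is admissible, then $F_\xi$ is an extension of $f_\xi$. There are countably many choices of parameters, so it suffices to treat one of them. We write $K=K_k$.

\medskip\noindent\textbf{Step 1:} The exceptional events.

Choose a finite $e^{-2k}$-dense subset, for $\|\cdot\|_k$, of the set of $K$-bounded framed points based in $\M$. Do the same for the ball $\|v\|_k\leq e^{-\delta k}$. We can do this so that there are $e^{O(k)}$ triples $(\bp',\bq',v')$ with entries in these sets. These sets do not depend on $\xi$.

Fix such a triple. Say that a $(K,\lambda)$-chain $\Gamma$ of length $Tk$ from $\bp'$ to $\bq'$ \emph{succeeds} if, for the map $F_\xi$, its $k$-error is less than $\frac12e^{\delta k}$ and
$$
\|\Delta(\Gamma)-v'\|_k<\tfrac12e^{-4\delta k}.
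$$
Among the variables of level $k$, this event involves only those indexed by
$$
I(\Gamma)=\{q\in Q_k:|\Pi z_i-q|\leq2e^{-k}\text{ for some }i\}.
$$
This set has at most $m=5^D(Tk+1)$ elements. Let $\Omega_I$ be the event that some chain with $I(\Gamma)=I$ succeeds. It is an open condition on $S_\xi$ in the $C^1$-topology, hence it is Borel.

Let $p$ be the volume of a ball of radius $e^{-5\delta k}$ in $\bbR^{D'}$, and let $N=e^{6D'\delta k}$. Condition on the variables of all levels other than $k$, and apply Lemma \ref{lem:resample}. The probability that no chain succeeds, although $N$ indices are $p$-pivotal, is at most
$$
O(k)\exp\big(-e^{D'\delta k}/O(k)\big).
$$
The sum of these bounds over all triples and all $k$ is finite. So almost every $\xi$ has the following property:
\begin{itemize}
\item[$(*)$] for all large $k$ and every triple $(\bp',\bq',v')$, if at least $e^{6D'\delta k}$ indices of $Q_k$ are $p$-pivotal, then some chain succeeds.
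\end{itemize}
Fix an admissible $\xi$ which satisfies $(*)$. The rest of the proof is deterministic, and constants may depend on $\xi$.

\medskip\noindent\textbf{Step 2:} Rich pairs give pivotal indices.

Let $k$ be large, let $(\bp,\bq)$ be $k$-rich for $F_\xi$, and let $\|v\|_k\leq e^{-\delta k}$. Choose a triple $(\bp',\bq',v')$ which is $e^{-2k}$-close to $(\bp,\bq,v)$. Take one of the chains of Definition \ref{def:rich} and move its endpoints to $\bp'$ and $\bq'$. By Lemma \ref{lem:move}, the new chain $\Gamma$ has $k$-error $O(e^{-k})$, so $\|\Delta(\Gamma)\|_k=O(ke^{-k})$.

Let $i$ be the marked index, and choose $q\in Q_k$ with $|z_i-q|\leq e^{-k}$. By item 4 of Definition \ref{def:rich}, different chains give different $q$. We show that $q$ is $p$-pivotal.

Add $w=(a,H)$, $|w|\leq1$, to $\xi_{k,q}$. By item 3, the point $z_i$ is the only point of $\Gamma$ in the support of this bump. So only the $i$-th error changes. At $z_i$ the bump equals $1$ and its derivative vanishes. Put $b=g_\xi(z_i)\in U$ and $z'=e^k(z_i-q)$. Then $F_\xi(z_i)$ and $d_{z_i}F_\xi$ change respectively by
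$$
e^{-Rk}\,d_b\Pi\,(a+Hz')+O(e^{-2Rk})
\quad\text{and}\quad
e^{-(R-1)k}\,d_b\Pi\,H\,d_{z_i}\Pi+O(e^{-Rk}).
$$
Hence the new $k$-error is $O(K^2)$, which is less than $\frac12e^{\delta k}$.

Let $P:\bbR^D\to\bbR^{d_c}$ be the neutral component of $C_{i+1}^{-1}\,d_b\Pi$. Let $V:\bbR^{d_c}\to\bbR^D$ be the restriction of $C_i$. By item 2, we have $d_{z_i}\Pi\,V=V$. Define the linear map
$$
\mathcal L(a,H)=\big(e^{-Rk}P(a+Hz'),\ e^{-(R-1)k}PHV\big).
$$
The new drift $\Delta_w$ satisfies
\begin{equation}\label{eqn:drift}
\|\Delta_w-\mathcal Lw\|_k=O(kK^2e^{-k}),\qquad\|\mathcal Lw\|_k=O(K^2|w|).
\end{equation}

By item 2 again, $C_{i+1}(\bbR^{d_c})$ lies in $T_{\Pi b}\M$, which is the image of $d_b\Pi$. So $P$ has a right inverse $P^+$ of norm $O(K)$. Also $V$ has a left inverse $V^+$ of norm at most $K$. Write $v'=(v_0,v_1)$, and set
$$
H_0=e^{(R-1)k}P^+v_1V^+,\qquad a_0=e^{Rk}P^+v_0-H_0z',\qquad w_0=(a_0,H_0).
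$$
Then $\mathcal Lw_0=v'$, and $|w_0|=O(K^2e^{-\delta k})<\frac12$. By \eqref{eqn:drift}, every $w$ with $|w-w_0|\leq e^{-5\delta k}$ satisfies
$$
\|\Delta_w-v'\|_k=O(K^2e^{-5\delta k})<\tfrac12e^{-4\delta k}.
$$
So $\Gamma$ succeeds for all these $w$, and $q$ is $p$-pivotal.

\medskip\noindent\textbf{Step 3:} Conclusion.

We have found at least $e^{6D'\delta k}$ $p$-pivotal indices. By $(*)$, some chain from $\bp'$ to $\bq'$ succeeds for $F_\xi$ itself. Move its endpoints to $\bp$ and $\bq$. By Lemma \ref{lem:move}, its $k$-error and its drift change by at most $2e^{-k}$. The resulting chain has $k$-error at most $e^{\delta k}$, and its drift is within $e^{-4\delta k}$ of $v$. Thus $f_\xi$ is steerable.

By Theorem \ref{thm:steer}, $f_\xi$ has the horseshoe property. As $k_*\to\infty$, almost every $\xi$ becomes admissible and $f_\xi\to f_0$ in $C^r$. This gives the density statement.
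\end{proof}

\end{document}
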